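\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theor}{Theorem}[subsection]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\def\bfP{\mathbf P}\def\bfZ{\mathbf Z}
\def\calA{\mathcal A}\def\calP{\mathcal P}\def\calX{\mathcal X}\def\calY{\mathcal Y}
\def\trdeg{\operatorname{tr.deg}}

\begin{document}

\title{Specialization of birational types modulo products with the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if two smooth proper schemes over a discrete valuation ring have birational generic fibers, then their closed fibers are birational, unless both are birational to products with $\bfP^2$. Being birational to such a product is itself preserved by specialization. More generally, the Kontsevich--Tschinkel volume of an snc model, taken modulo products with $\bfP^2$, depends only on the function field. The dimension, the characteristic and the residue field are arbitrary.
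\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Let $R$ be a discrete valuation ring with fraction field $K$ and residue field $k$, and let $\calX$ and $\calY$ be smooth proper $R$-schemes with geometrically connected fibers. The specialization problem asks whether $\calX_k$ and $\calY_k$ are birational whenever $\calX_K$ and $\calY_K$ are. When $k$ has characteristic zero, Kontsevich and Tschinkel \cite{KT} gave a positive answer, following the work of Nicaise and Shinder \cite{NS} on stable birational types. They attach to an snc model the alternating sum of the birational types of its strata, and deduce from weak factorization that this {\em volume} is independent of the model.

In positive and mixed characteristic, weak factorization is not available in general and the problem is open. Resolution of singularities was recently announced when the characteristic is large with respect to the dimension, see \cite{PS}, and rationality in families of threefolds was studied in \cite{dFF}. Without a restriction on either the dimension or the characteristic, the best results on birational types that we know of are two classical theorems. Matsusaka and Mumford \cite{MM} gave a positive answer when $\calX_k$ is not ruled, and Matsusaka proved that ruledness specializes, see \cite[Theorem~IV.1.6]{Kol}.

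Call a variety {\em $m$-ruled} if it is birational to a product with $\bfP^m$. In this paper both theorems are extended from $m=1$ to $m=2$. Thus, the specialization problem has a positive answer whenever $\calX_k$ is not $2$-ruled, and $2$-ruledness specializes, see Theorem~\ref{smoothth}. Both facts follow from Theorem~\ref{sncth}, which implies that the volume modulo $2$-ruled types is a birational invariant.

\begin{rem}
(i) This falls short of a full solution, since two $2$-ruled closed fibers are not compared. In particular, if $\calX_K$ is rational of dimension at least two, we prove that $\calX_k$ is birational to some $Z\times\bfP^2$, but not that it is rational.

(ii) The classical theorems rest on Abhyankar's lemma, which says that a non-ruled divisor appears on every regular model. This fails for the ruled divisors treated here: a blow-up can create or remove them. What survives is a pair of homology groups, built from these divisors and the double strata between them. The corresponding coefficient of the volume is only the Euler characteristic of this pair, so the groups give a finer obstruction to rationality, see Corollary~\ref{treecor}.
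\end{rem}

\subsection{The method}
We never compare two models directly. For each birational type $\Phi$ which is not $2$-ruled we define a two-term complex from the function field alone. Its generators are all divisors and all normal crossings points of codimension two that have type $\Phi$. We then show that any snc model computes the homology of this complex.

Given a model, every other divisor is reached by repeatedly blowing up its center. If the divisor is not $2$-ruled then the last center has codimension two, and the last blow-up also creates a double stratum of the same type. These two cancel in homology. The main point is to prove that, up to subdivision, {\em all} double strata of type $\Phi$ arise in this way. In effect, this is a local uniformization statement, and non-ruledness allows us to deduce it from the theory of two-dimensional regular local rings.

Several ideas are borrowed. The interpretation of the volume as an Euler characteristic goes back to Hrushovski and Kazhdan \cite{HK}, see also \cite{NO}. Thuillier \cite{Th} avoided weak factorization by comparing dual complexes with an intrinsic space of valuations. Our chains of nodes are segments in the valuative tree of \cite{FJ}, and the cancellation is an elementary instance of Forman's discrete Morse theory \cite{Fo}. Apart from standard commutative algebra, the proofs use only the three theorems of Abhyankar recalled in \S\ref{absec}.

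\subsection{Structure of the paper}
The complex is constructed in Section~\ref{valsec}, and its homology is computed in Theorem~\ref{mainth}. In Section~\ref{geomsec} we apply this to snc models and to smooth families.

\subsection{Future research}
To treat $2$-ruled types one must include triple strata, and then discarding the strata of other types no longer produces a complex. Indeed, a plane, an irrational curve on it and a rational point of that curve form a flag in which only the middle term would be discarded, so the differential would not square to zero. We do not know how to overcome this.

\section{The valuative case}\label{valsec}

\subsection{Conventions}

\subsubsection{The fields}
In Section~\ref{valsec}, $R$ is an excellent discrete valuation ring with uniformizer $\pi$, fraction field $K$ and residue field $k$, and $F/K$ is a finitely generated extension of transcendence degree $n$. The residue field of a local ring $B$ is denoted $\kappa(B)$. A field extension of $k$ is {\em $m$-ruled} if it is $k$-isomorphic to $l(u_1,\dots,u_m)$, where $l\supseteq k$ and the $u_i$ are indeterminates. We say {\em ruled} instead of $1$-ruled, and use the same terms for extensions of $K$.

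\subsubsection{Local models}
A {\em local model} is a local ring $R\subseteq B\subset F$ which dominates $R$, is essentially of finite type over $R$, and has fraction field $F$. By the dimension formula,
\begin{equation}\label{dimeq}
\dim B+\trdeg_k\kappa(B)=n+1.
\end{equation}
We say that $B$ is {\em snc} if it is regular and $\pi$ is a unit times a monomial in a regular system of parameters. The localizations of such a $B$ at the height one primes containing $\pi$ are called its {\em branches}. An snc local model of dimension one is a {\em divisor}, and an snc local model of dimension two with two branches is a {\em node}. Domination always includes the case of equality.

\subsection{Quadratic transforms}

\subsubsection{Abhyankar's theorems}\label{absec}
Let $B$ be a regular local ring of dimension $d\ge2$. A {\em transform} of $B$ is the local ring of the blow-up of its closed point at any point of the exceptional divisor. The transform at the generic point is a discrete valuation ring $E_B$ with
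$$\kappa(E_B)=\kappa(B)(u_1,\dots,u_{d-1}).$$
A transform of an snc local model $B$ is an snc local model. Its branches are $E_B$ and some of the branches of $B$. The following facts are \cite[Proposition~3, Lemma~12 and Theorem~3]{Ab}.

(A1) If a valuation ring $V$ birationally dominates $B$ and $\trdeg_{\kappa(B)}\kappa(V)=d-1$, then $V$ is obtained from $B$ by finitely many transforms.

(A2) The union of an infinite sequence of successive two-dimensional transforms of a two-dimensional $B$ is a valuation ring.

(A3) If $d=2$, then any two-dimensional regular local ring birationally dominating $B$ is obtained from $B$ by finitely many transforms.

Note that if $d=2$ in (A1), then $\kappa(V)=l(u)$ with $l$ finite over $\kappa(B)$. The next lemma is a special case of the well-known ruled residue theorem.

\begin{lem}\label{ruledlem}
Let $l/k$ be an extension of transcendence degree $n-1$, and let $D\supseteq k$ be a discrete valuation ring of $l(u)$ with $\trdeg_k\kappa(D)=n-1$. If $\kappa(D)$ is not ruled then $l\subset D$.
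\end{lem}
\begin{proof}
Otherwise $O=D\cap l$ is a discrete valuation ring and $\trdeg_k\kappa(O)\le n-2$. Therefore $\kappa(D)$ is transcendental over $\kappa(O)$, necessarily of transcendence degree one. The center of $D$ on $\bfP^1_O$ lies in the closed fiber. If it is the generic point of this fiber then $\kappa(D)=\kappa(O)(u)$. If it is a closed point then $\kappa(D)$ is ruled by (A1). Either case is a contradiction.
\end{proof}

\subsubsection{Subdivisions}
Let $N$ be a node with branches $E$ and $E'$. Exactly two transforms of $N$ are nodes: one has branches $E,E_N$ and the other has branches $E_N,E'$. We call them the {\em halves} of $N$. Both have residue field $\kappa(N)$.

Replacing a node by its halves finitely many times, we obtain a {\em subdivision} of $N$. It is a chain of nodes $N_1,\dots,N_r$ with {\em vertices} $E=E_0,E_1,\dots,E_r=E'$, where $E_{i-1}$ and $E_i$ are the branches of $N_i$. Any two subdivisions have a common refinement. A divisor is {\em interior} to $N$ if it equals $E_i$ with $0<i<r$ for some subdivision. Such a divisor dominates $N$ and has residue field $\kappa(N)(u)$.

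\begin{lem}\label{koeniglem}
For any node $N$ and elements $g_1,\dots,g_m\in F^\times$ there is a subdivision of $N$ each of whose nodes contains $g_j$ or $g_j^{-1}$ for every $j$.
\end{lem}
\begin{proof}
The iterated halves of $N$ form a binary tree, and the required property passes from a node to its halves. If infinitely many nodes of the tree lack it, then by K\"onig's lemma there is an infinite sequence of successive halves that lack it. By (A2) their union contains $g_j$ or $g_j^{-1}$ for every $j$. Hence so does some member of the sequence, a contradiction.
\end{proof}

\subsection{The complex of a birational type}

\subsubsection{Types}
Until the end of Section~\ref{valsec} we fix a finitely generated extension $\Phi/k$ of transcendence degree $n$ which is {\em not $2$-ruled}. A divisor $E$ has {\em type $\Phi$} if $\kappa(E)\simeq\Phi$ over $k$. A two-dimensional snc local model $P$ has {\em type $\Phi$} if $\kappa(P)(u)\simeq\Phi$ over $k$. In the latter case $\kappa(P)$ is not ruled. If $N$ is a node of type $\Phi$, then its halves and its interior divisors have type $\Phi$, though its branches need not.

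\subsubsection{The definition}
Let $C_0$ be the free abelian group on the symbols $[E]$, where $E$ is a divisor of type $\Phi$. For all other divisors we set $[E]=0$. Let $C_1$ be generated by the symbols $[N;E,E']$, where $N$ is a node of type $\Phi$ with branches $E,E'$, subject to the relations
\begin{equation}\label{releq}
[N;E,E']=-[N;E',E],\qquad [N;E,E']=[N';E,E_N]+[N'';E_N,E'],
\end{equation}
where $N'$ and $N''$ are the halves of $N$. The rule $\partial[N;E,E']=[E']-[E]$ respects these relations. We obtain a complex $C(F,\Phi)=(C_1\to C_0)$, whose homology groups are denoted $H_0(F,\Phi)$ and $H_1(F,\Phi)$. No model enters this definition.

\subsection{Atlases}

\subsubsection{The axioms}
By an {\em atlas} we mean a set $\calA$ of snc local models such that

(a) each divisor dominates exactly one member of $\calA$,

(b) the branches of any member of $\calA$ belong to $\calA$,

(c) only finitely many divisors in $\calA$ have a residue field which is not $2$-ruled.

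Let $C(\calA,\Phi)$ be the complex that is free in degree zero on the divisors of type $\Phi$ in $\calA$, and free in degree one on the nodes of type $\Phi$ in $\calA$, with an ordering of the branches chosen for each node. The differential is given by the same rule as above; this makes sense by (b). There is a natural map $C(\calA,\Phi)\to C(F,\Phi)$.

\subsubsection{Descendants}
Fix an atlas $\calA$. A {\em descendant} is a ring $B$ that admits a sequence $B_0\subset B_1\subset\dots\subset B_r=B$ of successive transforms with $B_0\in\calA$ and $r\ge0$. This sequence is unique. Indeed, $B$ is dominated by a divisor, namely by $B$ itself or by $E_B$, so $B_0$ is determined by (a). The inclusions are strict, and $B$ dominates at most one transform of each $B_i$ because blow-ups are separated.

We call this sequence the {\em history} of $B$ and $r$ the {\em depth} of $B$. If $r>0$ then $B_{r-1}$ is the {\em parent} of $B$. By (a), (\ref{dimeq}) and (A1), every divisor is a descendant. By (b) and induction on the depth, the branches of a descendant $B$ have depth at most that of $B$.

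\begin{lem}\label{parentlem}
Let $B$ be a descendant with parent $P$.

(i) If $B$ is a divisor and $\kappa(B)$ is not $2$-ruled, then $\dim P=2$, the field $\kappa(P)$ is not ruled, and $\kappa(B)=\kappa(P)(u)$.

(ii) If $B$ is a node and $\kappa(B)$ is not ruled, then $\dim P=2$ and $\kappa(B)=\kappa(P)$.
\end{lem}
\begin{proof}
Set $d=\dim P$. In (i) we have $B=E_P$, so $\kappa(B)=\kappa(P)(u_1,\dots,u_{d-1})$ and the claim follows. In (ii), $B$ is the local ring at the generic point of the intersection of the exceptional divisor with the strict transform of a branch of $P$. This intersection is a hyperplane in $\bfP^{d-1}_{\kappa(P)}$. Hence $\kappa(B)=\kappa(P)(u_1,\dots,u_{d-2})$, which forces $d=2$.
\end{proof}

\subsubsection{Uniformization of nodes}
An arbitrary node has no a priori relation to the atlas. For nodes of type $\Phi$, the following key lemma provides one.

\begin{lem}\label{keylem}
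Any node $N$ of type $\Phi$ has a subdivision consisting of descendants.
\end{lem}
\begin{proof}
It suffices to prove the claim for each node of some subdivision of $N$.

Step 1. {\em We can assume that no interior divisor of $N$ belongs to $\calA$.} The interior divisors have type $\Phi$, so by (c) only finitely many of them lie in $\calA$. Choose a subdivision having all of these among its vertices. An interior divisor of one of its nodes is interior to $N$ and is not a vertex of the subdivision, so it does not lie in $\calA$.

Step 2. {\em There is a two-dimensional descendant $M$ such that $E_N$ dominates $M$ and no branch of $M$ is interior to $N$.} The divisor $E_N$ has type $\Phi$ and does not belong to $\calA$. By Lemma~\ref{parentlem}(i), its history contains a two-dimensional ring with a non-ruled residue field. Let $M$ be the first such ring.

If $M\in\calA$ then its branches lie in $\calA$ by (b), and we are done by Step 1. Otherwise let $P$ be the parent of $M$. By the choice of $M$, either $\dim P\ge3$ or $\kappa(P)$ is ruled. In both cases $\kappa(E_P)$ is $2$-ruled, so $E_P$ is not interior to $N$. In addition, $M$ is not a node by Lemma~\ref{parentlem}(ii), so $E_P$ is its only branch.

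Step 3. {\em Choice of the subdivision.} Write $M$ as a localization of $R[g_1,\dots,g_m]$ with $g_j\in F^\times$. By Lemma~\ref{koeniglem}, there is a subdivision $N_1,\dots,N_r$ in which every node contains $g_j$ or $g_j^{-1}$ for each $j$. We can assume that $r\ge2$, and then $E_N$ is one of the vertices.

Step 4. {\em If a branch $E$ of $N_i$ dominates $M$, then $N_i$ dominates $M$.} By (A1) we have $\kappa(E)=l(u)$, where $l$ is finite over $\kappa(M)$. In particular, $\trdeg_kl=n-1$. The image $D$ of $N_i$ in $\kappa(E)$ is a discrete valuation ring of $\kappa(E)$. It contains $k$, and its residue field $\kappa(N)$ is non-ruled of transcendence degree $n-1$. Therefore $\kappa(M)\subseteq l\subset D$ by Lemma~\ref{ruledlem}.

Let $V\subset E$ be the preimage of $D$. It is a valuation ring of $F$ dominating $N_i$, and since $\kappa(M)\subset D$ it also dominates $M$. Thus $g_j\in V$ for every $j$. If $g_j^{-1}\in N_i$, then $g_j^{-1}$ is a unit of $V$ and hence a unit of $N_i$. So $g_j\in N_i$ in any case, and $R[g_1,\dots,g_m]\subseteq N_i$. As $V$ dominates both $M$ and $N_i$, it follows that $N_i$ dominates $M$.

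Step 5. {\em End of proof.} Assume that $N_i$ dominates $M$, and let $E'$ be a branch of $N_i$. Then $E'$ contains $M$, and its center on $M$ is a prime containing $\pi$. So either $E'$ dominates $M$ or $E'$ is a branch of $M$. If $E'$ is interior to $N$, the second case is excluded by Step 2.

Starting at $E_N$ and moving along the chain in both directions, we conclude from this and Step 4 that every $N_i$ dominates $M$. By (A3), every $N_i$ is then a descendant.
\end{proof}

\subsection{Computation of the homology}
We can now prove the main result of this section.

\begin{theor}\label{mainth}
Assume that $\Phi$ is not $2$-ruled. Then for any atlas $\calA$ the map $C(\calA,\Phi)\to C(F,\Phi)$ is a quasi-isomorphism.
\end{theor}
\begin{proof}
Step 1. {\em In the presentation of $C_1$ one can use descendants only.} Let $C'_1$ be the group defined by the generators and relations (\ref{releq}) with $N$ restricted to descendants. This makes sense because halves of descendants are descendants. By Lemma~\ref{keylem}, any node $N$ of type $\Phi$ has a subdivision into descendants. Send $[N;E,E']$ to the sum $\sum_i[N_i;E_{i-1},E_i]\in C'_1$. The sum is unchanged by refinement, so it is independent of the subdivision. It clearly respects (\ref{releq}), and the resulting map $C_1\to C'_1$ is inverse to the natural one.

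Step 2. {\em A basis of $C_0$.} Let $\calP$ be the set of all two-dimensional descendants of type $\Phi$. By Lemma~\ref{parentlem}(i) and the uniqueness of parents, $P\mapsto E_P$ is a bijection from $\calP$ onto the set of divisors of type $\Phi$ outside $\calA$. Thus $C_0$ has a basis consisting of the basis of $C_0(\calA,\Phi)$ and the elements $[E_P]$ with $P\in\calP$.

Step 3. {\em A basis of $C_1$.} For each $P\in\calP$ choose a branch $G_P$ of $P$. Let $N_P$ be the unique transform of $P$ which is a node with branches $G_P$ and $E_P$, and set
$$e_P=[N_P;G_P,E_P].$$
If $P$ has one branch then no other transform of $P$ is a node. If $P$ has two branches then there is exactly one more, namely the second half $N'_P$. All these nodes have type $\Phi$. Conversely, by Lemma~\ref{parentlem}(ii), any descendant node of type $\Phi$ outside $\calA$ is of the form $N_P$ or $N'_P$ for a unique $P\in\calP$.

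After ordering the branches of each node, the presentation from Step 1 has one generator for each descendant node of type $\Phi$, and one relation for each node $P\in\calP$. This relation expresses the generator of $N'_P$ in terms of $e_P$ and the generator of $P$, and $P$ has smaller depth than $N'_P$. So, by induction on the depth, the relations eliminate precisely the generators of the nodes $N'_P$. It follows that $C_1$ is free, with a basis consisting of the basis of $C_1(\calA,\Phi)$ and the elements $e_P$ with $P\in\calP$.

Step 4. {\em End of proof.} By Steps 2 and 3, $C(\calA,\Phi)$ is a subcomplex of $C(F,\Phi)$. The quotient has bases $\{e_P\}$ and $\{[E_P]\}$, both indexed by $\calP$, and
$$\partial e_P=[E_P]-[G_P].$$
The depth of $G_P$ is at most that of $P$, so it is smaller than the depth of $E_P$. Hence, in the quotient, $[G_P]$ is either zero or a basis element of smaller depth. The differential of the quotient is therefore unitriangular with respect to the depth, and so it is bijective.
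\end{proof}

\begin{cor}\label{vanishcor}
If $F$ is $2$-ruled over $K$, then $H_0(F,\Phi)=H_1(F,\Phi)=0$.
\end{cor}
\begin{proof}
Write $F=L(t_1,t_2)$ with $K\subseteq L$. Let $\calA$ consist of the local rings of the schemes $\bfP^2_O$ at the points of their closed fibers, where $O$ runs over all divisors of $L$. These rings are snc local models with a single branch. Every divisor in $\calA$ has residue field $\kappa(O)(t_1,t_2)$, which is $2$-ruled. So (b) and (c) hold and $C(\calA,\Phi)=0$. By Theorem~\ref{mainth}, it remains to check (a).

Let $E$ be a divisor of $F$, and set $O=E\cap L$. This is a discrete valuation ring dominating $R$. We have $\trdeg_{\kappa(O)}\kappa(E)\le2$ and $\trdeg_k\kappa(O)\le n-2$, so both are equalities by (\ref{dimeq}). Choose $x_1,\dots,x_{n-2}\in O$ whose residues are algebraically independent over $k$. Then $O$ is a localization of the normalization of $R[x_1,\dots,x_{n-2}]_{(\pi)}$ in $L$. This normalization is finite by excellence, so $O$ is a divisor of $L$.

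Now $E$ has a unique center on $\bfP^2_O$, and the center lies in the closed fiber. Since $O$ is the only divisor of $L$ dominated by $E$, this proves (a).
\end{proof}

\section{The geometric case}\label{geomsec}

\subsection{Snc models}

\subsubsection{The graph of a type}
Let $R$ be an excellent discrete valuation ring. An {\em snc model} is a regular integral scheme $\calX$, proper and flat over $R$, whose reduced closed fiber is a strict normal crossings divisor. Its components $X_i$ may have arbitrary multiplicities. A {\em double stratum} is an irreducible component of some $X_i\cap X_j$ with $i\neq j$.

Let $n=\dim\calX_K$, and let $\Phi/k$ be a finitely generated extension of transcendence degree $n$ which is not $2$-ruled. We define a graph $\Delta_\Phi(\calX)$ as follows. Its vertices are the $X_i$ with $k(X_i)\simeq\Phi$, and its edges are the double strata $D$ with $k(D\times\bfP^1)\simeq\Phi$. An edge $D\subseteq X_i\cap X_j$ has two ends, corresponding to $X_i$ and $X_j$. An end is attached to its component if that component is a vertex, and otherwise the end is called {\em open}.

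By $H_*(\Delta_\Phi(\calX))$ we denote the homology of the cellular complex of this graph, in which open ends contribute zero to the boundary.

\subsubsection{The truncated volume}
Let $\overline{\mathrm{Burn}}_n(k)$ be the free abelian group on the birational types of $n$-dimensional integral $k$-varieties, modulo the $2$-ruled types. Set
$$\overline{\mathrm{Vol}}(\calX)=\sum_i[X_i]-\sum_D[D\times\bfP^1]\in\overline{\mathrm{Burn}}_n(k),$$
where $D$ runs over the double strata. In the volume of \cite{KT}, a stratum lying on $r$ components is multiplied by an affine space of dimension $r-1$. The terms with $r\ge3$ are thus $2$-ruled, and $\overline{\mathrm{Vol}}(\calX)$ is the image of the full alternating sum.

\begin{theor}\label{sncth}
Let $\calX$ and $\calY$ be snc models over an excellent discrete valuation ring $R$, and assume that $\Phi$ is not $2$-ruled.

(i) Any birational map between $\calX_K$ and $\calY_K$ induces an isomorphism $$H_*(\Delta_\Phi(\calX))\simeq H_*(\Delta_\Phi(\calY)).$$ In particular, if such a map exists then $\overline{\mathrm{Vol}}(\calX)=\overline{\mathrm{Vol}}(\calY)$.

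(ii) If $\calX_K$ is $2$-ruled, then $H_*(\Delta_\Phi(\calX))=0$ and $\overline{\mathrm{Vol}}(\calX)=0$.
\end{theor}
\begin{proof}
Let $F$ be the function field of $\calX$, and let $\calA$ be the set of local rings of $\calX$ at the points of $\calX_k$. Axiom (a) is the valuative criterion of properness, and (b) and (c) are obvious. The divisors in $\calA$ correspond to the components and the nodes correspond to the double strata, so $C(\calA,\Phi)$ is the cellular complex of $\Delta_\Phi(\calX)$. By Theorem~\ref{mainth},
$$H_*(\Delta_\Phi(\calX))\simeq H_*(F,\Phi).$$
The right-hand side depends only on $F/K$, and by Corollary~\ref{vanishcor} it vanishes when $F$ is $2$-ruled. Finally, the coefficient of $\Phi$ in $\overline{\mathrm{Vol}}(\calX)$ is the Euler characteristic of the finite complex $C(\calA,\Phi)$.
\end{proof}

Unlike the volume, the next criterion cannot be defeated by cancellations between distant strata.

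\begin{cor}\label{treecor}
Assume that $\calX_K$ is $2$-ruled, for example rational of dimension at least two. Then every connected component of every graph $\Delta_\Phi(\calX)$ is a tree with exactly one open end. In particular, if $D\subseteq X_i\cap X_j$ is a double stratum and $D\times\bfP^1$ is not $2$-ruled, then $X_i$ or $X_j$ is birational to $D\times\bfP^1$.
\end{cor}
\begin{proof}
By Theorem~\ref{sncth}(ii), each connected component is acyclic. The vanishing of $H_0$ forces an open end. The vanishing of $H_1$ excludes both a cycle and a second open end, since a path between two open ends is a non-zero $1$-cycle. The last assertion says that no edge has two open ends.
\end{proof}

\subsection{Smooth families}
For smooth families the excellence assumption can be dropped.

\begin{theor}\label{smoothth}
Let $R$ be any discrete valuation ring, and let $\calX$ and $\calY$ be smooth proper $R$-schemes with geometrically connected fibers.

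(i) If $\calX_K$ and $\calY_K$ are birational over $K$, then either $\calX_k$ and $\calY_k$ are birational over $k$, or both are $2$-ruled over $k$.

(ii) If $\calX_K$ is $2$-ruled over $K$, then $\calX_k$ is $2$-ruled over $k$.
\end{theor}
\begin{proof}
The generic fibers are geometrically integral, so the hypotheses are preserved by base change to the completion of $R$. The closed fibers are unchanged by it. We can therefore assume that $R$ is complete, and hence excellent. Then $\calX$ and $\calY$ are snc models with $\overline{\mathrm{Vol}}(\calX)=[\calX_k]$ and $\overline{\mathrm{Vol}}(\calY)=[\calY_k]$.

In $\overline{\mathrm{Burn}}_n(k)$, the class of a variety vanishes if and only if the variety is $2$-ruled, and two non-zero classes of varieties coincide if and only if the varieties are birational. So both claims follow from Theorem~\ref{sncth}.
\end{proof}

\end{document}
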